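\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\ti}{\tilde}
\newcommand{\De}{\Delta}
\newcommand{\area}{\operatorname{area}}

\title{Non-uniformly Hyperbolic Complex Horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
ABSTRACT. We study the dynamics that follows a homoclinic tangency of a complex horseshoe, for parameters that are typical in the sense of Lebesgue measure. First we prove that, if the horseshoe is strongly dissipative, then for most parameters of a generic holomorphic unfolding all invariant measures near the horseshoe and the tangency have Lyapunov exponents bounded away from zero. The horseshoe may have dimension larger than two. Then we show that this happens inside a region of persistent tangencies of $Aut(\C^2)$. Finally we find a set of positive Lebesgue measure of complex H\'enon maps that are not hyperbolic, although all their invariant measures are hyperbolic of saddle type. These maps lie in the bifurcation locus and have no sinks.
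\end{small}

\section{Introduction}

Homoclinic bifurcations of real surfaces are governed by the geometry of a pair of regular Cantor sets. Newhouse \cite{n} used this to find open sets of diffeomorphisms with persistent tangencies, in which a residual subset has infinitely many sinks. Later work described what a typical parameter looks like. When a horseshoe of dimension less than one unfolds a tangency, most parameters are hyperbolic \cite{pt}. When the dimension is larger than one, persistent tangencies generically have positive density \cite{my}. Palis and Yoccoz \cite{py} proved that, if the dimension is not much larger than one, most parameters still give a \emph{non-uniformly hyperbolic horseshoe}, with no attractors. Their theorem belongs to the line of parameter exclusion results of Jakobson \cite{j}, Rees \cite{r} and Benedicks and Carleson \cite{bc}.

The part of this theory that produces tangencies has been carried over to automorphisms of $\C^2$. Buzzard \cite{buzz} found persistent tangencies and infinitely many sinks. Biebler \cite{bie} and Ara\'ujo and Moreira \cite{am} gave criteria for the stable intersection of Cantor sets in the plane. The density of stable intersections, and of the resulting tangencies, was studied in \cite{amz} and \cite{am2}. Dujardin and Lyubich \cite{dl} showed that tangencies are dense in the bifurcation locus of moderately dissipative H\'enon maps. Avila, Lyubich and Zhang have announced that a dissipative quadratic tangency always yields persistent ones (see \cite{d}). These results do not describe a Lebesgue typical map among the non-hyperbolic ones, and we know of no earlier parameter exclusion theorem in this setting.

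The objective of this paper is to prove one. Let $\kappa$ be a large absolute constant, fixed in Section \ref{excl}. We say that a complex horseshoe $\Lambda$ of $f$ is \emph{strongly dissipative} if
\[\sup_{\zeta\in\Lambda,\ n\geq1}\ \|Df^n|_{E^s(\zeta)}\|\cdot\|Df^n|_{E^u(\zeta)}\|^{\kappa+2}<\infty .\]
For a H\'enon map this holds for every horseshoe, provided that the Jacobian is at most $\|Df\|^{-\kappa-1}$ in modulus, the norm being taken over the Julia set. The condition makes one of the two Cantor sets thin. The other may have any dimension below two, so $\Lambda$ may have dimension larger than two.

In the second section we attach to a generically unfolding tangency a natural set $V_\delta$. It consists of a fixed neighbourhood of $\Lambda$ and finitely many iterates of a box of size $\delta\times\delta^2$ around the point of tangency. The corresponding scale in the parameter is $\delta^2$.

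\begin{thmA}
Let $(f_t)$ be a holomorphic family in $Aut(\C^2)$. Suppose that a fixed point of a strongly dissipative horseshoe of $f_0$ has a quadratic homoclinic tangency that unfolds with non-zero speed. Then there is $\chi>0$ such that, for every small $\delta$, the following holds for all $t$ in the disc $|t|<\delta^2$ outside a set of relative area at most $\delta^{c}$, where $c>0$ is an absolute constant. Every ergodic invariant probability measure of $f_t$ carried by $V_\delta$ has Lyapunov exponents $\chi^-\leq-\chi$ and $\chi^+\geq\chi$. In particular, every periodic orbit in $V_\delta$ is a saddle.
\end{thmA}

The exclusion of parameters is done in the third section. The general plan comes from \cite{bc} and its developments \cite{wy}, \cite{ta}, \cite{be}: an orbit close to a tangency recovers its loss of expansion by following a critical orbit, and critical orbits are controlled by a large deviation estimate. The use of strong dissipation at Pliss times is also familiar, see \cite{cp}. Our implementation constructs neither a critical set nor partitions of the parameter space. We show instead that the bad parameters of a given combinatorial type are separated from each other at many scales, so that they form a porous set.

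In the fourth section we use the recurrent compact criterion of \cite{am} to show that Theorem A applies inside the Newhouse region.

\begin{thmB}
There is a family as in Theorem A with the following property. For every small $\delta$ and every $|t|<\delta^2$, the stable and unstable manifolds of the horseshoe of $f_t$ have a tangency in $V_\delta$, and all automorphisms close to $f_t$ also have a tangency between these manifolds.
\end{thmB}

So no parameter of this disc is hyperbolic, yet most of them have no sink in $V_\delta$. We end the paper with a global result, an analogue for polynomial automorphisms of the theorem of Rees. Let $\mathcal H_d$ be the space of maps
\begin{equation}\label{henon}
f(x,y)=\big(Q(x^2+t+y)+bx,\ s(x^2+t+y)\big),\qquad \deg Q=d,\quad b,s\in\C^*,\quad t\in\C .
\end{equation}
Up to affine conjugacy, these are all the compositions of two generalized H\'enon maps of degrees $2$ and $d$.

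\begin{thmC}
For every large $n$ there are $\chi>0$ and a subset of $\mathcal H_{2^n}$ of positive Lebesgue measure whose elements $f$ have the following properties.
\begin{enumerate}
\item The map $f$ is not hyperbolic. It has a horseshoe whose stable and unstable manifolds are tangent, and it lies in the bifurcation locus.
\item Every ergodic invariant probability measure of $f$ on $\C^2$ has exponents $\chi^-\leq-\chi$ and $\chi^+\geq\chi$. In particular all periodic points are saddles, and $f$ has no sinks.
\end{enumerate}
\end{thmC}

Thus the maps with infinitely many sinks, which are residual in the bifurcation locus of moderately dissipative families \cite{dl}, miss a part of that locus of positive measure. We made no effort to optimize $\kappa$, and we do not treat horseshoes with weak dissipation. We also do not prove that the maps of Theorem C lie in the interior of the bifurcation locus.

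\section{Folded horseshoes and their relation to homoclinic tangencies.}

In this section we define the class of maps for which parameters will be excluded and state the result about them. We then show that the return map near a tangency belongs to this class. Throughout, $D(r)$ is the disc of radius $r$ centred at $0$, and
\[\gamma=0.51,\qquad\theta=10^{-4}.\]

\subsection{Folded horseshoes.}

\begin{definition}
A \emph{folded horseshoe of size $\e$} is given by a disc of parameters $\Omega\subset D(1)$ of radius $\tau$, a countable set of \emph{labels} $w$, and holomorphic functions $\alpha_w(x,x',t)$ and $\beta_w(x,x',t)$ on $D(3)\times D(3)\times D(2)$. Writing $A=\partial_{x'}\beta_w$ and $B=\partial_x\alpha_w$, we require:
\begin{enumerate}[label=(F\arabic*)]
\item $|\beta_w|\leq10$, and the partial derivatives of $\alpha_w$ and $\beta_w$ of orders one and two have modulus at most $\e$.
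\item $A\neq0$, $|\partial_xA|\leq\e|A|$, $|\partial_{x'}A|\leq|A|$ and $|\partial_tA|\leq|A|^{1/2}$. The function $B$ and its first partial derivatives have modulus at most $|A|^\kappa$.
\item For fixed $(x,t)$, the maps $x'\mapsto\beta_w(x,x',t)$ are injective and have disjoint images.
\item For any labels $w,\ti w$ and points $(x,x',t)$, $(x,\ti x',t)$ we have
\[|\partial_x\beta_w-\partial_x\beta_{\ti w}|\leq\e|\beta_w-\beta_{\ti w}|+|A|^2+|\ti A|^2.\]
\item For $r\leq\e$, the functions $\alpha_w(0,\cdot,\cdot)$ can be divided into at most $r^{-3/\kappa}$ groups of diameter at most $r$ in the uniform norm.
\end{enumerate}
\end{definition}

By (F3) we can define a map $\Phi_t(x,y)=(x',y')$ by the equations
\begin{equation}\label{model}
x^2+t+y=\beta_w(x,x',t),\qquad y'=\alpha_w(x,x',t).
\end{equation}
A \emph{trajectory} is a finite or infinite sequence of points $\zeta_j=(x_j,y_j)$ with $\zeta_{j+1}=\Phi_t(\zeta_j)$. It is an \emph{orbit} if $t\in\Omega$ and $|x_j|\leq1$ for all $j$. Let $w_j$ be the label of the step from $j$ to $j+1$. Let $A_j$, $B_j$, $h_j$ and $\alpha'_j$ be the values of $A$, $B$, $2x-\partial_x\beta_{w_j}$ and $\partial_{x'}\alpha_{w_j}$ at that step. The derivative of the step is
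\[M_j=\frac1{A_j}\begin{bmatrix}h_j&1\\ \alpha'_jh_j+A_jB_j&\alpha'_j\end{bmatrix}.\]
We put $\lambda_j=10/|A_j|$, $L_{ij}=\lambda_i\cdots\lambda_{j-1}$ and $M_{ij}=M_{j-1}\cdots M_i$. For $\e$ small,
\[\|M_j\|\leq\lambda_j,\qquad |\det M_j|=|B_j/A_j|\leq\lambda_j^{-\kappa/2}.\]
We say that a time $j$ of an orbit is \emph{critical} if $|h_j+\alpha'_{j-1}|\leq|A_j|^{1/2}+3|B_{j-1}|$. Let $a_*\leq\e$ be an upper bound for $|A_j|$ at the critical times of all orbits.

\begin{theorem}\label{main}
There are absolute constants $\kappa$ and $\e_0$ with the following property. For every folded horseshoe of size $\e\leq\e_0$ with $a_*\leq\tau$, there is a set $\mathcal B\subset\Omega$ with $\area(\mathcal B)\leq\tau^2a_*^{\theta/5}$ such that, for $t\in\Omega\setminus\mathcal B$, every orbit $(\zeta_j)_{j\geq0}$ has infinitely many pairs of times $m<n$ with
\[L_{0m}\leq L_{mn}^2\qquad\text{and}\qquad\|M_{mn}\|\geq L_{mn}^{1-\gamma}.\]
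\end{theorem}

\begin{corollary}\label{expo}
Let $t\in\Omega\setminus\mathcal B$ and let $\mu$ be a compactly supported ergodic measure of an automorphism $f$. Suppose that $\mu$-almost every orbit induces, in some fixed coordinates, an orbit of $\Phi_t$ whose $j$-th step takes at most $\chi_0^{-1}\log\lambda_j$ iterates of $f$. Then $\chi^+(\mu)\geq(1-\gamma)\chi_0$ and $\chi^-(\mu)\leq-\chi^+(\mu)$.
\end{corollary}

\begin{proof}
For $\eta>0$ and a typical point $\zeta$, Oseledets' theorem gives $\|Df^{n'}(f^{m'}\zeta)\|\leq C\exp((\chi^++\eta)n'+\eta m')$ for all $m',n'\geq0$. A pair from Theorem \ref{main} corresponds to $n'\leq\chi_0^{-1}\log L_{mn}$ and $m'\leq2\chi_0^{-1}\log L_{mn}$. Hence
\[(1-\gamma)\log L_{mn}\leq C'+(\max(\chi^+,0)+3\eta)\,\chi_0^{-1}\log L_{mn}.\]
Since $L_{mn}\to\infty$, the first claim follows. The second holds because $|\det M_j|<1$.
\end{proof}

\subsection{The return map near a tangency.}

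Let $(f_t)$ be as in Theorem A. Call the horseshoe $\Lambda$, the fixed point $p$ and the point of tangency $q$. By the Morse lemma with parameters, after reparametrizing $t$ there are coordinates $(x,y)$ centred at $q$ in which the two pieces of $W^u(p)$ and $W^s(p)$ are
\[\{y=0\}\qquad\text{and}\qquad\{z=0\},\quad\text{where } z=x^2+t+y.\]

Fix a Markov partition of $\Lambda$ into small pieces, with disjoint neighbourhoods whose closures avoid $q$. We take these neighbourhoods inside the domain of a semi-invariant stable foliation. By \cite[Theorem 2.1]{am}, such a foliation exists and its tangent field is $C^1$, uniformly for small $t$. Let $U$ be a smaller neighbourhood of $\Lambda$. Choose $N_0$ so that $f_0^i(q)$ lies in $U$, close to $p$, whenever $|i|\geq N_0$. Define
\[Q_\delta=\{|x|\leq\delta,\ |y|\leq\delta^2\},\qquad V_\delta=U\cup\bigcup_{|i|\leq N_0}f_t^i(Q_\delta).\]

\begin{proof}[Proof of Theorem A]
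Between two consecutive visits to $Q_\delta$, an orbit contained in $V_\delta$ has an itinerary $w$ in the Markov partition. This word begins and ends with long runs of the symbol of $p$. Let $u_w$ and $s_w$ be the expansion and the contraction along $w$. By continuity, $s_w\lesssim u_w^{-\kappa-1}$ if $U$ and $t$ are small.

We use the standard description of the branches of a horseshoe as crossed mappings (see \cite{ho}). The return along $w$ has the form \eqref{model}, with $\alpha_w$ and $\beta_w$ holomorphic and bounded by $1$ on a polydisc $D(r_0)^3$ that does not depend on $w$. On this polydisc $|\partial_{x'}\beta_w|\asymp u_w^{-1}$ and $|\partial_x\alpha_w|\asymp s_w$, uniformly in $(x,x')$. The functions $\alpha_w$ and $\beta_w$ do not vanish, since the points of $\{z=0\}$ never return and those of $\{y=0\}$ are not returns.

We keep only the words for which $|\alpha_w|,|\beta_w|\leq3\delta^2$ at some point with $|x|,|x'|\leq\delta$ and $|t|\leq\delta^2$. They include all the words that occur in $V_\delta$. By Harnack's inequality, $|\alpha_w|,|\beta_w|\leq4\delta^2$ on $D(\delta^{1/2})^3$, and $\log u_w$ and $\log s_w$ vary there by a factor $1+O(\delta^{1/2})$. Now divide $x$ and $x'$ by $\delta$, and divide $y$, $z$ and $t$ by $\delta^2$. We claim that the result is a folded horseshoe of size $\e=C\delta^{1/2}$ with $\Omega=D(1)$.

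Cauchy's estimates give (F1). The initial run near $p$ gives $u_w\gtrsim\delta^{-2}$. Therefore
\[u_w^{-1}\lesssim|A|\asymp(\delta u_w)^{-1}\lesssim u_w^{-1/2},\qquad |B|\asymp s_w/\delta\lesssim u_w^{-\kappa-1/2}.\]
Bounded distortion in $(x,x')$, Harnack's inequality in $t$ and Cauchy's estimates then give (F2). Property (F3) holds because a point determines its first return and its itinerary.

Before rescaling, $\partial_x\beta_w$ differs from the slope of the stable foliation by $O(s_w/u_w)$. That slope is Lipschitz in $z$, and after rescaling its Lipschitz constant is $O(\delta)$. This gives (F4).

For (F5), note that all the words end with a common run of the symbol of $p$ whose contraction is comparable to $\delta^2$. Two of the functions $\alpha_w$ are $r$-close if, before this run, their words share a block with contraction at most $cr$. The shortest such blocks have expansion $O(r^{-1/(\kappa+1)})$. An area count in an unstable disc shows that there are $O(R^2)$ blocks with expansion at most $R$. This gives (F5) for $\delta$ small.

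Finally, $\log(1/|A|)\geq\frac12\log u_w-C$, which is at least $\chi_0$ times the return time, for some $\chi_0>0$ independent of $\delta$. An ergodic measure carried by $V_\delta$ that does not charge $Q_\delta$ lives on the continuation of $\Lambda$. To the other ones we apply Corollary \ref{expo}, with $\tau=1$ and $a_*=\e$.
\end{proof}

\section{The exclusion of parameters.}\label{excl}

In this section we prove Theorem \ref{main}. We first define the bad parameters and check that the other ones have the stated property. Then we prove four lemmas that compare nearby orbits. In the last subsection we use them to estimate the area of the bad set.

The letters $C$ and $c$ denote positive constants. Those that appear in exponents are absolute, while the others, and those implicit in $\lesssim$, may depend on $\kappa$. The number $\e$ is chosen last, and $o(1)$ refers to $\e\to0$.

\subsection{Records and failures.}

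Let $e=(0,1)$, $N_j=A_jM_j/10$ and $N_{ij}=N_{j-1}\cdots N_i$. Then $\|N_j\|\leq1$, $|N_je|\geq1/10$ and $|\det N_j|\leq\lambda_j^{-\kappa/2}$. The \emph{normalized growth} of a vector $v$ based at $\zeta_i$ is
\[G_{ij}(v)=\frac{|N_{ij}v|}{|v|}=\frac{|M_{ij}v|}{L_{ij}|v|}.\]
It does not increase with $j$.

Write $v_j=M_{ij}v$. A time $k\geq i$ is a \emph{record} of $v$ if the maximum of $|v_j|L_{ij}^{\gamma-1}$ over $i\leq j\leq k$ is attained at $k$. In that case $G_{jk}(v_j)\geq L_{jk}^{-\gamma}$ and $|v_j|\leq|v_k|$ for $i\leq j\leq k$. If $k$ is a record and none of the times $k+1,\dots,j$ is, then $G_{kj}(v_k)<L_{kj}^{-\gamma}$. The time $i+1$ is always a record of $e$.

A non-zero vector $v_0$ at $\zeta_0$ has \emph{a past of size $P$} if, for some $m<0$, the orbit is defined from time $m$, $L_{m0}\geq P$, and $|v_j|\leq|v_0|$ for $m\leq j\leq0$.

\begin{definition}
A \emph{failure} at $t$ consists of an orbit, a vector $v_0$ and a time $k\geq1$ such that, with $L_*=L_{0,k-1}$:
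\begin{enumerate}[label=(\roman*)]
\item $v_0$ has a past of size $L_*^{1/2}$;
\item $G_{0j}(v_0)<L_{0j}^{-\gamma}$ for $1\leq j<k$;
\item $G_{0k}(e)<L_*^{-\theta}/10$.
\end{enumerate}
We call $L_*$ its \emph{scale}. Let $\mathcal B$ be the set of $t\in\Omega$ that have a failure.
\end{definition}

Conditions (i) and (ii) say that $\zeta_0$ is very close to a tangency. So the absence of failures is a Collet--Eckmann condition. A failure always has $k\geq2$. The set $\mathcal B$ is an $F_\sigma$, and this remains true jointly in any further parameters.

\begin{lemma}\label{good}
If $t\notin\mathcal B$, the conclusion of Theorem \ref{main} holds.
\end{lemma}

\begin{proof}
Start with the vector $e$ at time $m_0=0$. If it has infinitely many records we are done. Otherwise let $m_1$ be the last one and put $P_1=L_{m_0m_1}$. Let $k$ be the first time with $L_{m_1k}>P_1^2$. The image of $e$ at time $m_1$ satisfies (i) and (ii) up to time $k$. Hence $G_{m_1k}(e)\geq L_{m_1k}^{-\theta}/10$.

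Start again with $e$ at time $m_1$. The last inequality gives a record $n\leq k$ with $L_{m_1n}^{\gamma}\geq L_{m_1k}^{\gamma-\theta}/10$, so $L_{m_1n}\geq P_1^{3/2}$. Repeat this procedure. If at some stage there are infinitely many records, we are done. If not, we obtain times $m_i$ such that $m_{i+1}$ is a record of $e$ started at $m_i$, and $P_i=L_{m_{i-1}m_i}$ satisfies $P_{i+1}\geq P_i^{3/2}$. Then $L_{0m_i}\leq P_i^3\leq P_{i+1}^2$, and the pairs $(m_i,m_{i+1})$ have the required properties.
\end{proof}

\subsection{Comparing two orbits.}

Given two trajectories $\zeta_j$ and $\ti\zeta_j$, with parameters $t$ and $\ti t$, we write $\De_j=(\De x_j,\De y_j)=\ti\zeta_j-\zeta_j$ and $\De t=\ti t-t$. If their labels agree at the step $j$, then
\begin{equation}\label{diff}
A_j\De x_{j+1}=h_j\De x_j+\De y_j+\De t+R_j,\qquad \De y_{j+1}=B_j\De x_j+\alpha'_j\De x_{j+1}+R_j'.
\end{equation}
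By (F1), both $|R_j|$ and $|R'_j|/\e$ are $O(|\De t|+|\De_j|^2+|\De_{j+1}|^2)$. If $|\De t|\leq|A_j|$, then (F2) gives the better bound
\begin{equation}\label{rem}
|R_j|\lesssim\e^{1/2}|\De t|+|\De x_j|^2+|A_j||\De x_{j+1}|^2 .
\end{equation}

\begin{lemma}\label{shadow}
Let $\zeta_0,\dots,\zeta_k$ be an orbit, $u$ a vector at $\zeta_0$, and $u_j=M_{0j}u$. Given $\ti\zeta_0$ and $\ti t$, put
\[S=|\De_0-u|+|\De t|+\sum_{j=0}^k\frac{|u_j|^2}{L_{0j}}.\]
If $L_{0k}S\leq c$, then the trajectory of $\ti\zeta_0$ has the same first $k$ labels, $\ti L_{ij}\asymp L_{ij}$, and $|\De_j-u_j|\lesssim L_{0j}S$ for $j\leq k$.
\end{lemma}

\begin{proof}
Suppose that $|\De_i-u_i|\leq C_1L_{0i}S$ for $i\leq j$. Since $|u_i|^2\leq L_{0i}S$, the quantity $|M_j\De_j|+\lambda_j(|\De t|+|\De_j|^2)$ is small. By (F2) and Rouch\'e's theorem, the equations \eqref{model} with label $w_j$ have a solution with $|\De_{j+1}|$ at most a constant times this quantity. By (F3) it is the next point of the trajectory. From \eqref{diff} and \eqref{rem},
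\[|\De_{j+1}-M_j\De_j|\lesssim\lambda_j(|\De t|+|\De_j|^2)+|\De_{j+1}|^2.\]
Propagating these errors with $\|M_{ij}\|\leq L_{ij}$, we get
\[|\De_{j+1}-u_{j+1}|\lesssim L_{0,j+1}\Big(|\De_0-u|+\sum_{i\leq j+1}\frac{|\De t|+|\De_i|^2}{L_{0i}}\Big)\lesssim L_{0,j+1}S\,(1+C_1^2L_{0k}S).\]
This closes the induction if $C_1$ is large and $c$ is small. Finally, (F2) gives $|\log(\ti\lambda_j/\lambda_j)|\lesssim(L_{0,j+1}S)^{1/2}$, and these bounds have a bounded sum.
\end{proof}

The next lemma says that a vector with a bounded past is almost horizontal, and that nearby trajectories line up with it.

\begin{lemma}\label{wron}
Let $v_j=M_{0j}v_0$ satisfy $|v_j|\leq2|v_k|$ for $0\leq j\leq k$, where $k\geq1$. After multiplication by a scalar, $v_k=(1,\sigma)$ with $|\sigma-\alpha'_{k-1}|\leq3|B_{k-1}|$. Let $\ti\zeta_j$ be a trajectory with the same labels and put $\De=\max_{j\leq k}|\De_j|$.
\begin{enumerate}[label=(\alph*)]
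\item We have $|\De y_k-\sigma\De x_k|\lesssim\e\,(|\det(v_0,\De_0)|+|\De t|+\De^2)$.
\item If $\ti v_j$ are vectors along $\ti\zeta_j$ with the same properties and $\ti v_k=(1,\ti\sigma)$, then $|\ti\sigma-\sigma|\lesssim\e\,(|\det(v_0,\ti v_0)|+|\De t|+\De)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_j$ be the first coordinate of $v_j$. The second coordinate of $v_{j+1}$ is $B_j\xi_j+\alpha'_j\xi_{j+1}$, which gives the bound on $\sigma$. A direct computation from \eqref{diff} shows that
\[\det(v_{j+1},\De_{j+1})=-\frac{B_j}{A_j}\Big(\det(v_j,\De_j)+\xi_j(\De t+R_j)\Big)+\xi_{j+1}R'_j .\]
Since $|B_j/A_j|\leq\e$ and $|\xi_j|\leq3$, summing gives (a). The vectors $\ti v_j$ satisfy equations of the form \eqref{diff}, without the term $\De t$, and with $|R_j|+|R'_j|/\e\lesssim|\De t|+\De$. The same identity then gives (b).
\end{proof}

Now we show that the vectors with a long past are tangent, with great precision, to a small number of curves.

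\begin{lemma}\label{classes}
There is an absolute constant $C$ such that the following holds with $\nu=C/\kappa$, for $\kappa$ large and $L\geq1/\e$. The triples $(t,\zeta_0,v_0)$ for which $v_0$ has a past of size $L^{1/2}$ can be divided into at most $L^\nu$ classes. For each class there is a holomorphic function $\varphi(x,t)$, defined on a bidisc that contains the pair $(x_0,t)$ of every member, such that
\[|\varphi_x|+|\varphi_t|+|\varphi_{xx}|=o(1),\qquad|\varphi_{xt}|\leq L^\nu .\]
Moreover every member, with $v_0$ of slope $\sigma$, satisfies $|y_0-\varphi(x_0,t)|+|\sigma-\varphi_x(x_0,t)|\leq L^{-2}$.
\end{lemma}

\begin{proof}
Normalize $v_0=(1,\sigma)$. Put $R=L^{10/\kappa}$ and let $m<0$ be the last time with $L_{m0}\geq R$. If $\lambda_m\leq R$ (case I) let $b=m$. Otherwise (case II) let $b=m+1$. In both cases $L_{b0}\leq R^2$.

Two triples are in the same class if they have the same case and the same $b$, and their points $(t,\zeta_b)$ lie in the same cell of a grid of mesh $R^{-C_1}$. In case I we also ask the directions of $v_b$ to lie in the same cell of such a grid. In case II we also ask the functions $\alpha_{w_m}(0,\cdot,\cdot)$ to lie in the same group of (F5), with $r=L^{-3}$. There are at most $R^C$ classes.

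Fix a class and a representative of it. We choose coordinates $(s,\eta)$ centred at the point $\zeta_b$ of the representative. In case I they are unitary and affine, with $v_b$ parallel to $\partial_s$. In case II they are $s=x-x_b$ and $\eta=y-\alpha_{w_m}(x_m,x,t)$, where $w_m$, $x_m$ and $x_b$ are those of the representative. In case II we have $|A_m|^\kappa\leq L^{-5}$, so (F2) and Cauchy's estimates give
\begin{equation}\label{eta}
|\eta(\zeta_b)|+|d\eta(v_b)|\lesssim L^{-3}\qquad\text{for every member.}
\end{equation}

By Lemma \ref{shadow}, the map $(s,\eta,t)\mapsto(x_0,y_0)$ is holomorphic and bounded on a polydisc of radius $cR^{-2}$. So its derivatives of order $i$ are $O(R^{2i})$ on a smaller polydisc. At the representative we have $|\partial_sx_0|\gtrsim1$, because $|v_b|\leq|v_0|$ and, in case II, because of \eqref{eta}. Therefore we can write $y_0=\psi(x_0,\eta,t)$ on a polydisc of radius $R^{-C}$. The derivative $\psi_\eta$ is the Jacobian of the map divided by $\partial_sx_0$. Hence $|\psi_\eta|\lesssim L_{b0}^{-\kappa/2}$, which is at most $L^{-5}$ in case I and at most $1$ in case II.

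Put $\varphi=\psi(\cdot,0,\cdot)$. In both cases every member satisfies $|y_0-\varphi|\lesssim L^{-3}$. Since $\sigma=\psi_x+\psi_\eta\,d\eta(v_b)$, Cauchy's estimates give $|\sigma-\varphi_x|\lesssim R^CL^{-3}$. They also give $|\varphi_{xt}|\leq R^C$.

It remains to bound the other derivatives. At the representative, the images of $\partial_s$ are proportional to the $v_j$, up to an error $O(R^2L^{-3})$. So Lemma \ref{wron} applies to them. Apply part (a) to the trajectories that start on $\{\eta=0\}$, and let them tend to the representative. The initial determinant is zero in case I and is $O(\e(|\De t|+|\De_b|^2))$ in case II. We find that $\varphi_x$, $\varphi_t$ and $\varphi_{xx}$ are $O(\e)$ at the representative. If $b=0$, this is just (F1). By Cauchy's estimates these derivatives are $o(1)$ on a bidisc of radius $R^{-C}$, for a larger $C$. Finally we choose $C_1$ so that all members lie in this bidisc.
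\end{proof}

From now on $\kappa$ is fixed so that $\nu\leq10^{-4}\theta$. The last lemma says that the points of an almost horizontal curve at which the tangent vector grows poorly are close to each other. An orbit $\zeta_0,\dots,\zeta_k$ is \emph{$g$-deep} for a vector $v$ if
\[G_{0j}(e)\geq L_{0,j-1}^{-\theta}/10\quad\text{for }1\leq j\leq k,\qquad\text{and}\qquad G_{0k}(v)\leq g\,G_{0k}(e).\]

\begin{lemma}\label{sep}
Suppose that two orbits of the same length $k\geq 1$ are $g$-deep for $(1,\sigma)$ and $(1,\ti\sigma)$ respectively, with $|\sigma|,|\ti\sigma|\leq1$. Their labels may differ. Then
\[|2\De x_0+\ti\sigma-\sigma|\lesssim g+\e\,(|\De_0|+|\De t|).\]
\end{lemma}

\begin{proof}
Let $p_j\in\C$ minimize $|N_{0j}(1,-p)|$, and put $\omega_j=N_{0j}e$. Then $N_{0j}(1,-p_j)$ is orthogonal to $\omega_j$. Since $(1,\sigma)=(1,-p_k)+(p_k+\sigma)e$, we get $|p_k+\sigma|\leq2g$. So, with $d=|\De_0|+|\De t|$, it is enough to prove that
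\begin{equation}\label{lip}
|\ti p_k-p_k-2\De x_0|\lesssim\e d.
\end{equation}

Write $H_j=100N_j^*N_j/(1+|\alpha_j'|^2)$. This matrix equals $(h_j,1)^*(h_j,1)+Y_j$, where $Y_j=O(|A_jB_j|)$. Let $\omega^\perp$ be the vector orthogonal to $\omega$ with $\det(\omega^\perp,\omega)=|\omega|^2$. Then $p_0=0$ and
\begin{equation}\label{incr}
p_{j+1}-p_j=\det N_{0j}\cdot\frac{\langle H_j\omega_j^\perp,\omega_j\rangle}{|\omega_j|^2\,\langle H_j\omega_j,\omega_j\rangle}.
\end{equation}
Both factors in the denominator are $\gtrsim L_{0j}^{-2\theta}$, so $|p_{j+1}-p_j|\lesssim L_{0j}^{1-\kappa/2}$. Also $p_1=h_0+O(|Y_0|)$. In particular $p_k=2x_0+O(\e)$, which proves \eqref{lip} when $d\geq c$.

Otherwise let $m\leq k$ be the largest index with $L_{0m}d\leq c$. By Lemma \ref{shadow}, the first $m$ labels agree and $|\De_j|\lesssim L_{0j}d$ for $j\leq m$. For these $j$ it follows that
\[|\ti\omega_j-\omega_j|\lesssim L_{0j}d,\qquad|\det\ti N_{0j}-\det N_{0j}|\lesssim L_{0j}^{1-\kappa/2}d.\]
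We claim that, for $j\leq m$ and $j<k$,
\begin{equation}\label{hy}
|\ti h_j-h_j-2\De x_j|+|\ti Y_j-Y_j|\lesssim\e L_{0j}d .
\end{equation}
For $j<m$ this follows from (F1) and (F2), because $|A_j||\De x_{j+1}|\lesssim L_{0j}d$. If $j=m<k$, then $L_{0,m+1}d>c$. We also have $\ti L_{0,m+1}d\gtrsim1$, for otherwise Lemma \ref{shadow}, applied to the second orbit, would make $\ti L_{0,m+1}$ comparable to $L_{0,m+1}$. Hence $|A_m|+|\ti A_m|\lesssim L_{0m}d$. This bounds $Y_m$ and $\ti Y_m$. The bound on $h_m$ follows from (F4), after moving $(\ti x_m,\ti t)$ to $(x_m,t)$ by means of (F1) and (F2).

By \eqref{hy}, $\ti p_1-p_1=2\De x_0+O(\e d)$. For $1\leq j\leq m$, the increments \eqref{incr} of the two orbits differ by $O(L_{0j}^{2-\kappa/2}d)$. The increments with $j>m$ add up to $O(L_{0,m+1}^{1-\kappa/2}+\ti L_{0,m+1}^{1-\kappa/2})=O(\e d)$. This proves \eqref{lip}.
\end{proof}

\subsection{The bad parameters form a porous set.}

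For $L$ a power of $2$, let $\mathcal B_L$ be the set of parameters that have a failure of scale in $[L,2L)$ and none of smaller scale. These sets cover $\mathcal B$. For each $t\in\mathcal B_L$ we choose one such failure.

By Lemma \ref{wron} and by (ii) with $j=1$, the time $0$ of a failure is critical. So $|A_0|\leq a_*$ and $L\geq1/a_*$. Because there is no failure of smaller scale,
\begin{equation}\label{ce}
G_{0j}(e)\geq L_{0,j-1}^{-\theta}/10\qquad\text{for }1\leq j<k .
\end{equation}

Put $E_j=M_{0j}e$. Let $1=k_1<\dots<k_s$ be the records of $e$ in $[1,k-1]$, and let $k_{s+1}=k$. Define
\[P_i=L_{0k_i},\qquad D_i=|E_{k_i}|,\qquad g_i=G_{k_ik_{i+1}}(E_{k_i})\ \ (i<s),\qquad g_s=\max\{G_{k_sk}(E_{k_s}),\,L_*^{-\theta}\}.\]
By (iii) and \eqref{ce}, and because $g_i\geq L_{k_ik_{i+1}}^{-\gamma}$ for $i<s$, we have
\begin{equation}\label{basic}
L^{-2\theta}\lesssim\prod_{i=1}^sg_i\leq L^{-\theta},\qquad D_i\gtrsim P_i^{1-\theta},\qquad D_{i+1}/D_i\geq\max\{g_i^{-1/2},\e^{\gamma-1}\}.
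\end{equation}

\begin{lemma}\label{deep}
For $1\leq i\leq s$ we have $g_i\geq P_i^{-2\theta}$, and the orbit $\zeta_{k_i},\dots,\zeta_{k_{i+1}}$ is $Cg_i^{1-2\theta}$-deep for $E_{k_i}$.
\end{lemma}

\begin{proof}
Let $k'=k_{i+1}-1$. By monotonicity and \eqref{ce}, $G_{k_ik'}(E_{k_i})\geq g_i/10$. There is no record in $(k_i,k']$, so $L_{k_ik'}\leq100g_i^{-2}$. On the other hand, $g_i\geq L_{0k'}^{-\theta}/10$. Together these give $g_i\geq P_i^{-2\theta}$, and then $L_{k_ik'}\leq P_i^{5\theta}<L$.

The vector $E_{k_i}$ has a past of size $P_i$, and it satisfies (ii) up to the time $k'$. There is no failure of scale less than $L$. Hence $G_{k_ij}(e)\geq L_{k_i,j-1}^{-\theta}/10$ for $k_i<j\leq k_{i+1}$. In particular $G_{k_ik_{i+1}}(e)\gtrsim g_i^{2\theta}$, while $G_{k_ik_{i+1}}(E_{k_i})\leq g_i$.
\end{proof}

The \emph{type} of the failure consists of its class in Lemma \ref{classes}, the times $k_1,\dots,k_{s+1}$, and the integer parts of the numbers $\log P_i$ and $\log(1/g_i)$. Since $k\leq1+\log(2L)/\log(1/\e)=o(\log L)$, there are at most $L^{\nu+o(1)}$ types. For a large constant $C_2$, and with $g_0=1$, consider the intervals
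\begin{align*}
I_i&=\big[\log D_i,\ \log D_i+\tfrac12\log(1/g_i)-C_2\big], &&1\leq i\leq s,\\
J_i&=\big[\log D_{i+1},\ \log D_{i+1}+\tfrac1{10}\log(1/g_i)+C_2\big], &&0\leq i<s .
\end{align*}
Some $I_i$ may be empty. Let $\mathcal U(t)$ be the union of the $I_i$, minus the union of the $J_i$, minus $[0,100\nu\log L]$.

\begin{lemma}\label{gap}
If $t$ and $\ti t$ in $\mathcal B_L$ have failures of the same type, then $\log(1/|\De t|)\notin\mathcal U(t)$.
\end{lemma}

\begin{proof}
Suppose that $\log(1/|\De t|)$ lies in $\mathcal U(t)\cap I_i$. Then $|\De t|\leq L^{-100\nu}$ and
\begin{equation}\label{hyp}
e^{C_2}g_i^{1/2}\leq D_i|\De t|\leq1,\qquad D_{p+1}|\De t|\leq e^{-C_2}g_p^{1/10}\quad\text{for }0\leq p<i .
\end{equation}
We will show that at time $k_i$ the two orbits are too far apart for both to be deep.

\emph{Step 1: the initial points.} Up to time $k-1$, both orbits are $10L^{\theta-\gamma}$-deep for their vectors $v_0$ and $\ti v_0$. By Lemma \ref{classes},
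\[|\ti\sigma-\sigma|+|\De y_0|\lesssim o(1)|\De x_0|+L^\nu|\De t|+L^{-2}.\]
So Lemma \ref{sep} gives $|\De x_0|\lesssim L^{\theta-\gamma}+L^\nu|\De t|$. Since $L^\nu|\De t|\leq|\De t|^{0.99}\leq D_i^{-0.99}$, we conclude that $|\De x_0|\lesssim P_i^{\theta-\gamma}$.

\emph{Step 2: an intermediate trajectory.} Let $\hat\zeta_j$ be the trajectory, with parameter $\ti t$, of the point
\[\hat\zeta_0=\big(x_0,\ y_0+\varphi(x_0,\ti t)-\varphi(x_0,t)\big).\]
Then $\hat\zeta_0-\ti\zeta_0=u+O(|\De x_0|^2+L^{-2})$, where $u=-\De x_0\,(1,\ti\sigma)$. Apply Lemma \ref{shadow} to the orbit $\ti\zeta_0,\dots,\ti\zeta_{k_i}$. By (ii), $|u_j|\lesssim|\De x_0|\ti L_{0j}^{1-\gamma}$. As $\gamma>1/2$, this gives $S\lesssim|\De x_0|^2+L^{-2}$. Hence $\hat\zeta$ and $\ti\zeta$ have the same labels up to time $k_i$, and
\begin{equation}\label{bind}
|\hat\zeta_j-\ti\zeta_j|\lesssim P_i^{1-2\gamma+2\theta}\leq P_i^{-1/100}\qquad\text{for }j\leq k_i .
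\end{equation}

\emph{Step 3: the effect of the parameter.} Write $\hat\De_j=\hat\zeta_j-\zeta_j$, and let $\xi_j$ be the first coordinate of $E_j$. We show by induction on $p\leq i$ that $\hat\zeta$ and $\zeta$ have the same labels up to time $k_p$, and that
\begin{equation}\label{ind}
\hat\De x_{k_p}=\xi_{k_p}\De t\,(1+\eta_p)\quad\text{with }|\eta_p|\leq\tfrac12,\qquad\max_{j\leq k_p}|\hat\De_j|\leq2|\hat\De x_{k_p}| .
\end{equation}
We have $\hat\De_0=(0,o(1)\De t)$ and $\xi_1=1/A_0$. So for $p=1$ the claim follows from Lemma \ref{shadow}, \eqref{diff}, \eqref{rem} and \eqref{hyp}, with $|\eta_1|\lesssim o(1)+e^{-C_2}$.

Assume \eqref{ind} for some $p<i$, and write $k'=k_p$ and $k''=k_{p+1}$. Let $u$ be the multiple of $E_{k'}$ with first coordinate $\hat\De x_{k'}$. The vectors $E_0$ and $\hat\De_0$ are both vertical, so Lemma \ref{wron}(a) gives $|\hat\De_{k'}-u|\lesssim|\De t|+|u|^2$. We apply Lemma \ref{shadow} between the times $k'$ and $k''$. Put $Y=|u_{k''}|=L_{k'k''}\,g_p|u|$, so that $Y\asymp D_{p+1}|\De t|$. With $G_j=G_{jk''}(E_j)$ we have $|u_j|=Y/(L_{jk''}G_j)$, and therefore
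\[L_{k'k''}S\lesssim\frac{Y|\De t|}{g_p|u|}+Y^2\sum_{j=k'}^{k''}\frac1{L_{jk''}G_j^2}.\]
We know that $G_j\geq g_p$, and that $G_j\geq L_{jk''}^{-\gamma}$ because $k''$ is a record. Hence $G_j^{-2}\leq L_{jk''}^{1.95\gamma}g_p^{-1/20}$, where $1.95\gamma<1$. So the sum is $O(g_p^{-1/20})$. Using Lemma \ref{deep}, \eqref{basic} and \eqref{hyp}, we obtain
\[\frac{L_{k'k''}S}{Y}\lesssim\frac1{g_pD_p}+Yg_p^{-1/20}\lesssim P_p^{-1/2}+\big(e^{-C_2}D_{p+1}|\De t|\big)^{1/2}.\]
This bounds the relative error $|\eta_{p+1}-\eta_p|$, up to a constant. The numbers $P_p$ and $D_p$ grow geometrically and $D_i|\De t|\leq1$. So these errors add up to $o(1)+O(e^{-C_2/2})$. Since $|u_j|\leq Y$ for all $j$, the second part of \eqref{ind} also follows.

\emph{Step 4: conclusion.} By \eqref{hyp} and Lemma \ref{deep}, $D_i|\De t|\geq P_i^{-\theta}$, which is much larger than the error in \eqref{bind}. So the two original orbits have the same labels up to time $k_i$, and $X=|\De x_{k_i}|$ satisfies
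\[X\asymp D_i|\De t|\geq e^{C_2}g_i^{1/2},\qquad\max_{j\leq k_i}|\De_j|+|\De t|\lesssim X.\]
The time $k_i$ is a record for both. By Lemma \ref{wron}(b), the slopes of $E_{k_i}$ and $\ti E_{k_i}$ differ by $O(\e X)$. Lemmas \ref{deep} and \ref{sep} then give $X\lesssim g_i^{1-2\theta}+\e X$. This is a contradiction if $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{good} it remains to estimate the area of $\mathcal B$. Let $\mathcal E$ be the set of $t\in\mathcal B_L$ whose failure has a given type. By \eqref{basic}, the intervals $I_i$ are disjoint, and $\mathcal U(t)$ has length at least
\[\big(\tfrac12-\tfrac1{10}\big)\theta\log L-100\nu\log L-O(k)\geq\tfrac\theta3\log L.\]
It has $O(k)=o(\log L)$ components. It is contained in $[\log(1/\tau),2\log L]$, since $D_1\geq1/a_*\geq1/\tau$. By Lemma \ref{gap}, for every $t\in\mathcal E$ there are at least $N=\frac\theta{15}\log L$ integers $n$, with $L^{-2}\leq100^{-n}\leq\tau$, such that
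\[\mathcal E\cap\{\ti t:\ 100^{-n-1}\leq|\ti t-t|\leq2\cdot100^{-n}\}=\emptyset .\]

Consider the nested grids of squares of side $100^{-n}\leq\tau$. Call a square \emph{thin} if $\mathcal E$ meets at most $9$ of its $10^4$ children. Every point of $\mathcal E$ lies in at least $N$ thin squares. Give each square that meets $\mathcal E$ a weight equal to its area times $(10^4/9)^m$, where $m$ is the number of its thin strict ancestors. The total weight does not increase from one generation to the next, and it is $O(\tau^2)$ in the first generation. Hence $\mathcal E$ has outer area at most $C\tau^2(9/10^4)^N\leq\tau^2L^{-\theta/3}$.

Summing over the types, $\mathcal B_L$ has outer area at most $\tau^2L^{-\theta/4}$. Summing over the powers of two $L\geq1/a_*$ finishes the proof.
\end{proof}

\section{A strongly dissipative version of Buzzard's example.}

In this section we prove Theorem B. We take the horseshoe of \cite{buzz}, in the form used in \cite{am}, and make its contraction much stronger. We need two facts from \cite{am}. The first is that a complex horseshoe defines two conformal Cantor sets, which vary continuously with the map, and that tangencies correspond to their intersections along a disc of tangencies. The second is the \emph{recurrent compact criterion}. It says that if every element of a compact set $\mathcal L$ of relative affine configurations is sent into the interior of $\mathcal L$ by some renormalization, then every element of $\mathcal L$ has stable intersection.

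\begin{proof}[Proof of Theorem B]
Let $P=\{-1,0,1\}+i\{-1,0,1\}$ and $r=4^{-\kappa-2}$, and let $\mu\in(3,4)$ be very close to $3$. Define
\[K=\Big\{\sum_{j\geq0}b_j\mu^{-j}:b_j\in P\Big\},\qquad K'=\Big\{\sum_{j\geq0}b_jr^j:b_j\in P\Big\}.\]
The convex hull of $K$ is a square $S$. The cells of level $n$ of $K$ are obtained by removing horizontal and vertical strips from $S$. These strips have width at most $\omega=(\mu-3)/(\mu-1)$, and parallel ones are at least $2\mu^{-n}$ apart.

Put $s_0=r^2/100$ and choose $\mu$ so that $\omega\leq rs_0/100$. Let $\mathcal L$ be the set of configurations $(K,\alpha K'+\beta)$ such that $rs_0/4\leq|\alpha|\leq s_0$ and the disc of centre $\beta$ and radius $10|\alpha|$ lies in $S$. We check that $\mathcal L$ is recurrent.

Given an element of $\mathcal L$, let $n$ be the largest integer with $\mu^nr|\alpha|<s_0$. Then $\mu^nr|\alpha|\geq s_0/4$ and $\mu^{-n}\geq r^2/4$. So the disc of centre $\beta$ and radius $2|\alpha|$ meets at most one horizontal and one vertical strip of level at most $n$. At most three points of $P$ lie within $1/10$ of any given line. Hence, for some $b\in P$, the disc of centre $\beta+\alpha b$ and radius $|\alpha|/20$ lies in a cell of level $n$. Renormalizing to this cell and to the piece $b+rK'$ gives an interior point of $\mathcal L$.

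Now we construct the family. Let $S^+$ be a square slightly larger than $S$. For $b\in P$, put
\[F(z,w)=(rz+b,\ \mu(w-b))\qquad\text{on }S^+\times(b+S^+/\mu).\]
This defines a strongly dissipative horseshoe, with Cantor sets $K$ and $K'$ and a fixed point at the origin. On a small ball around $(0,\frac12)$ put $F(z,w)=(w,\ z+(w-\frac12)^2)$. This creates a quadratic homoclinic tangency.

The ten domains are convex and are separated by the coordinate $w$. Their images are separated by the coordinate $z$. So both unions are polynomially convex. A theorem of Forstneri\v c and Rosay \cite[Theorem 2.3]{fr} says that finitely many automorphisms, restricted to disjoint star-shaped compact sets, can be simultaneously approximated by a single automorphism when the images are disjoint and both unions are polynomially convex. So $F$ is approximated by some $f\in Aut(\C^2)$.

By Runge's theorem there is a polynomial $\psi(w)$ that is close to $1$ near $\frac12$ and close to $0$ on the squares $b+S^+/\mu$. Put $f_t(z,w)=f(z+t\psi(w),w)$. This family has a quadratic tangency, unfolding with non-zero speed, at some small value of $t$. We take that value as the origin. If the approximations are good enough, Theorem A applies, and the criterion holds for the Cantor sets of $f_t$ on a neighbourhood of the compact set $\mathcal L$.

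Let $|t|<\delta^2$. On the disc of tangencies the two Cantor sets are centred at points at distance $O(|t|)$ from each other, and their small pieces are in nearly affine position. Take the central piece of the first set of size comparable to $C\delta^2$, with $C$ large. Take the central piece of the second set whose relative scale is between $rs_0/2$ and $s_0/2$. Their relative configuration is close to an element of $\mathcal L$, so they have stable intersection. The second piece is much smaller than $\delta^2$, so the resulting tangency lies in $Q_\delta$.
\end{proof}

\section{A set of positive measure of H\'enon maps.}

In this section we prove Theorem C. We first choose maps of the form \eqref{henon} whose bounded orbits are exactly described by a folded horseshoe. Then we show that the parameters with a tangency occupy more area than those excluded by Theorem \ref{main}. Constants may now depend on the polynomial $q$ chosen below but not on $n$, and $o(1)$ refers to $n\to\infty$.

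\subsection{The family.}

Put $\eta=\theta/(1000\kappa)$. Shishikura \cite{sh} proved that some $z^2+c$, with $c$ in the boundary of the Mandelbrot set, has hyperbolic sets of dimension arbitrarily close to two. These sets persist under perturbation. So we can choose a nearby $c$ outside the Mandelbrot set whose Julia set has dimension $d>2-\eta$. Let $q$ be a linear conjugate of $z^2+c$ whose Julia set $J$ lies in $D(1/10)$. Then $q$ is even and hyperbolic, $|q'|\leq6$ on $J$, and $c_0=\operatorname{dist}(0,J)>0$.

Fix $z_*\in J$, and $r_0$ so small that the disc of centre $z_*$ and radius $100r_0$ avoids the critical orbit. The polynomial $Q=(q^n-z_*)/r_0$ has $2^n$ univalent inverse branches $g_w$ on $D(100)$, with disjoint images. Put $z_w=g_w(0)$ and $a_w=|g'_w(0)|$. For large $n$ we have $7^{-n}\leq a_w=o(1)$. By an area count there is a label $o$ with $a_o\leq1.4^{-n}$.

The conformal measure on $J$ is Ahlfors $d$-regular, and it gives mass comparable to $a_w^d$ to the set $g_w(D(1))$ (see \cite{pu}). With Koebe's theorem, this yields
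\begin{equation}\label{frost}
\sum_wa_w^d\asymp1,\qquad\sum_{w'\neq w,\ |z_{w'}-z_w|\leq r}a_{w'}^d\lesssim r^d .
\end{equation}
Also, $|Q(z)|\geq2500|z|^2$ for $|z|\geq1/5$. Everything below remains valid for the polynomials of degree $2^n$ close enough to $Q$.

Put $\rho=(\min_wa_w)^\kappa$. We consider the maps \eqref{henon} with
\[\rho/2<|b|<\rho,\qquad s\in\mathcal A=\{\rho<|s|<2\rho\},\qquad t\in\Omega=\{|t-z_o|<2a_o\}.\]
Along an orbit, the numbers $z_j=x_j^2+t+y_j$ satisfy
\begin{equation}\label{rec}
x_j^2=z_j-t-sz_{j-1},\qquad Q(z_j)=x_{j+1}-bx_j .
\end{equation}

\begin{lemma}\label{fam}
For large $n$, the functions $\beta_w=g_w(x'-bx)$ and $\alpha_w=s\beta_w$ define a folded horseshoe of size $\e_0$, with $a_*\leq2a_o=\tau$. Every bounded two-sided orbit of $f$ is an orbit of this folded horseshoe.
\end{lemma}

\begin{proof}
Here $A=g_w'$, $B=-sbg'_w$ and $\partial_x\beta_w=-bA$. Properties (F1)--(F4) follow from Koebe's theorem and the choice of $\rho$. For (F5), all the $\alpha_w$ form a single group if $r\geq\rho$, and there are only $2^n\leq\rho^{-3/\kappa}$ of them.

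At a critical time we have $|x_j|\leq|A_j|^{1/2}$, so $|z_j-t|\leq2|A_j|$. Then $t$ lies both in $g_{w_j}(D(20))$ and in $g_o(D(20))$. Hence $w_j=o$ and $|A_j|\leq2a_o$.

For a bounded orbit put $X=\sup|x_j|$ and $Z=\sup|z_j|$. By \eqref{rec}, $X^2\leq2Z+1/5$. If $Z>1/5$, then also $2500Z^2\leq2X$, which is impossible. So $Z\leq1/5$ and $X<1$, and each $z_j$ equals $g_w(x_{j+1}-bx_j)$ for some $w$.
\end{proof}

Every invariant probability measure is carried by bounded orbits. So Theorem \ref{main} and Corollary \ref{expo} give part (2) of Theorem C for all $t\in\Omega$ outside a set of area
\begin{equation}\label{bad}
O\big(a_o^{2+\theta/5}\big).
\end{equation}

\subsection{Tangencies.}

Let $\mathcal W$ be the set of labels with $|z_w-z_o|\geq c_0$. The points $z_w$ come in pairs $\pm z_w$, and $\mathcal W$ contains at least one label from each pair. So $\#\mathcal W\geq2^{n-1}$ and $\sum_{w\in\mathcal W}a_w^d\asymp1$.

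For the moment we allow all $t$ and $s$ with $|t-z_o|<c_0/4$ and $|s|<c_0/4$. For each $w\in\mathcal W$ fix a branch of the square root on the disc of centre $z_w-z_o$ and radius $c_0/2$. With these branches and with labels in $\mathcal W$, the equations \eqref{rec} define a contraction on the space of sequences $(x_j)$. Its fixed points form a horseshoe $\Lambda$.

In the same way, a past $\pi=(\dots,w_{-2},w_{-1})$ with labels in $\mathcal W$ determines a piece of unstable manifold of $\Lambda$, of the form $y=\alpha_\pi(x,t,s)$. A future $\omega=(w_1,w_2,\dots)$ with labels in $\mathcal W$, preceded by the label $w_0=o$, determines a piece of stable manifold $x^2+t+y=\beta_\omega(x,t,s)$. These functions are holomorphic for $|x|<1$, and their derivatives in $x$ and $t$ are $o(1)$.

Suppose that $\pi$ and $\pi'$ first differ at the position $-m$, and that $\omega$ and $\omega'$ first differ at the position $k$. Subtract the equations \eqref{rec} of the two solutions. Each common label $w$ multiplies the difference by a factor comparable to $|sb|a_w$ in the past, and to $a_w$ in the future. Hence, on the whole domain,
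\begin{equation}\label{uv}
\rho^{3m}\leq\frac{|\alpha_{\pi'}-\alpha_\pi|}{|s|^m}\leq1,\qquad c^ka_oa_{w_1}\cdots a_{w_{k-1}}|z_{w_k}-z_{w'_k}|\leq|\beta_{\omega'}-\beta_\omega|\leq1 .
\end{equation}

Let $F_{\pi\omega}(t,s)$ be the critical value of $x\mapsto x^2+t+\alpha_\pi-\beta_\omega$. Then $\partial_tF_{\pi\omega}=1+o(1)$. So there is a unique parameter $t_{\pi\omega}(s)$ at which the two pieces are tangent, and it is holomorphic for $|s|<c_0/4$. It belongs to $\Omega$ when $s\in\mathcal A$. Let $\mathcal T(s)$ be the compact set of all the $t_{\pi\omega}(s)$.

\begin{lemma}\label{mars}
For $s$ in a subset of $\mathcal A$ of positive area, $\area\mathcal T(s)\gtrsim a_o^2\rho^{8\eta}$.
\end{lemma}

\begin{proof}
We adapt Kaufman's proof \cite{k} of Marstrand's theorem. Take two pairs $(\pi,\omega)$ and $(\pi',\omega')$ as in \eqref{uv}. Let $U(s)$ and $V(s)$ be the values of $\alpha_{\pi'}-\alpha_\pi$ and $\beta_{\omega'}-\beta_\omega$ at the parameter $t_{\pi\omega}(s)$ and at the point of tangency of the first pair. Put $G(s)=F_{\pi'\omega'}(t_{\pi\omega}(s),s)$, so that $|G|\asymp|t_{\pi'\omega'}-t_{\pi\omega}|$. By \eqref{uv} and Harnack's inequality in $x$, the $x$-derivatives of the two differences are $O(|U|\log(1/|U|))$ and $O(|V|\log(1/|V|))$. Hence
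\[G=U-V+O\big((|U|+|V|)^{3/2}\big).\]
Let $\mathsf d=\inf_{\mathcal A}\max(|U|,|V|)$. We claim that
\begin{equation}\label{trans}
\area\{s\in\mathcal A:|G(s)|\leq r\}\lesssim\rho^2(r/\mathsf d)^2 .
\end{equation}
We may assume that $r\leq\mathsf d/10$. At a point of this set, $U/V$ is close to $1$, so $\log(1/|V|)\lesssim m\log(1/\rho)$. The functions $U/s^m$ and $V$ have no zeros and are bounded by $1$ for $|s|<c_0/4$. By Harnack's inequality, their logarithmic derivatives near this point are $O(m\log(1/\rho))=o(m/\rho)$. Therefore $G$ is univalent, with $|G'|\gtrsim m\,\mathsf d/\rho$, on a disc of radius $c\rho/m$ around the point. We can cover the set by $O(m^2)$ such discs, and \eqref{trans} follows.

Give the pasts the uniform Bernoulli measure on $\mathcal W$. Give the futures the Bernoulli measure with weights proportional to $a_w^d$. Let $\mathbf m$ be the product measure, and fix $(\pi,\omega)$. By \eqref{frost} and \eqref{uv}, the futures $\omega'$ with $\inf|V|\leq r$ have measure at most
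\[\sum_{k\geq1}C^k(a_{w_1}\cdots a_{w_{k-1}})^{\eta}\,(r/a_o)^{2-2\eta}\lesssim(r/a_o)^{2-2\eta}.\]
On $\mathcal A$ we have $|U|\geq\rho^{4m}$. Moreover $\#\mathcal W\geq2^{n-1}\geq\rho^{-12\eta}$, because $\rho\geq7^{-\kappa n}$. So the pasts $\pi'$ with $\inf|U|\leq r$ have measure at most $\min\{1,(r/\rho^4)^{3\eta}\}$. Multiplying the two bounds and summing over dyadic $r$, we get
\[\iint\mathsf d^{-2}\,d\mathbf m\,d\mathbf m\lesssim a_o^{-2}\rho^{-8\eta}.\]

By \eqref{trans} and Fatou's lemma, for half of the $s\in\mathcal A$ we have
\[\liminf_{r\to0}\ r^{-2}\,(\mathbf m\times\mathbf m)\{|t_{\pi'\omega'}(s)-t_{\pi\omega}(s)|\leq r\}\lesssim a_o^{-2}\rho^{-8\eta}.\]
For these $s$, the image of $\mathbf m$ under $(\pi,\omega)\mapsto t_{\pi\omega}(s)$ has a density whose squared $L^2$ norm obeys the same bound. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem C]
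We have $\rho^{8\eta}\geq7^{-8\eta\kappa n}$ and $a_o^{\theta/5}\leq1.4^{-\theta n/5}$. By the choice of $\eta$, the area in Lemma \ref{mars} is much larger than \eqref{bad} when $n$ is large. So, for each $(Q,b)$ in an open set and each $s$ in a set of positive area, the set $\mathcal T(s)\setminus\mathcal B$ has positive area. By Fubini's theorem, the corresponding maps form a set of positive measure in $\mathcal H_{2^n}$. They satisfy (2).

Each of these maps has a tangency between the stable and unstable manifolds of $\Lambda$, at a point of the Julia set. So it is not hyperbolic. Finally, we can approximate $\pi$ and $\omega$ by sequences that are eventually equal to one fixed label. This shows that the map is a limit of maps with a homoclinic tangency of a saddle fixed point. These tangencies are not persistent in $t$, since $\partial_tF_{\pi\omega}\neq0$. Such a tangency cannot occur in a weakly stable family \cite{dl}, so the map lies in the bifurcation locus.
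\end{proof}

\end{document}
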